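# Harmonic analysis on arithmetic surfaces and Manin's conjecture for moduli of rank two bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic mass formula for vector bundles of rank two on an arithmetic surface. It establishes the Manin–Peyre conjecture, over every number field, for the moduli space of stable rank two bundles with fixed determinant of odd degree on any curve of genus at least two. In particular, we count the rational points on every smooth intersection of two quadrics in $\mathbb P^5$ that contains a rational line.

## 1. Introduction

Osipov and Parshin [OP1] developed harmonic analysis on the adelic spaces of algebraic and arithmetic surfaces. Their aim was to carry over to dimension two what the Poisson formula gives for global fields. For surfaces over a finite field they obtained the Riemann–Roch theorem in this way [OP2]. Another classical consequence of the Poisson formula is Siegel's mass formula, which counts vector bundles on a curve [We, HN]. The present paper does two things.

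First, we prove a mass formula for bundles of rank two on an arithmetic surface. Let $C$ be a smooth projective geometrically connected curve of genus $g\ge2$ over a number field $k$, and let $\Lambda$ be a line bundle of odd degree on $C$. Let $M$ be the moduli space of stable rank two bundles with determinant $\Lambda$. It is a smooth Fano variety of dimension $3g-3$ and Picard rank one. Its rational points extend to bundles on a model of $C$, and the anticanonical height $H$ plays the role of $\exp(4c_2-c_1^2)$.

Let $\mathcal T\subset M(k)$ be the thin set of bundles $E$ that have a line subbundle $L$, defined over $k$, with $\deg E-2\deg L\le g-1$. We prove (Theorem 1 and Corollary 2) that
$$\#\{x\in M(k)\setminus\mathcal T:\ H(x)\le B\}\ \sim\ \tfrac12\,\tau\big(M(\mathbb A_k)\big)\,B\qquad(B\to\infty),$$
where $\tau$ is the Tamagawa measure, and that these points are equidistributed with respect to $\tau$. This is the conjecture of Manin [FMT], with Peyre's constant and a thin exceptional set [Pe1, Pe2].

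Second, we deduce the same conjecture for every smooth intersection of two quadrics in $\mathbb P^5_k$ containing a $k$-line (Theorem 2). These are pairs of quadratic forms in six variables. For comparison, the circle method of [LRV] requires ten. The exceptional set of Fano threefolds is studied in [Ga]. We know of no earlier asymptotic formula over a number field for any of the varieties $M$.

The proof counts bundles with a section in two ways, as in Siegel's mean value theorem. Summing over the sections first gives the number of bundles times a volume. Alternatively, one fixes the zero scheme of the section. Duality on the surface and the Poisson formula then produce a sum over curves on the surface. The zero frequency gives Peyre's constant. The trivial bound for the other frequencies exceeds the main term, because the canonical class is positive. These frequencies are governed by the zeta functions of horizontal curves, and we show that stability forces their polar parts to cancel.

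To bound what remains we need a zero-free half-plane for Dedekind zeta functions that is independent of the degree. This was obtained in the recent preprints [CT, Li], following [OA]. It is stated as Theorem A and used only in Proposition 4.

The description of bundles with a section by extensions is Serre's construction. Its geometry on a curve is due to Bertram and Thaddeus [Be, Th]. Castravet [Ca] used the same two descriptions to study rational curves on $M$. Sums over modifications along a fibre, as in Proposition 1, appear in the work of Yoshioka and Kapranov [Yo, Ka]. From the formalism of [OP1] we need only the Poisson formula for locally compact groups. We do not obtain an error term, and we do not treat higher rank or threefolds without a rational line.

## 2. Notations and agreements

Put $D=[k:\mathbb Q]$. The absolute values $|\cdot|_v$ are normalized to satisfy the product formula, and norms on $k_v$-spaces are homogeneous with respect to them. The letter $S$ denotes a finite set of places containing a sufficiently large fixed set $S_0$. Thus $\mathcal O_S$ is a principal ideal domain, and all fixed varieties and bundles have good models over it. We put $k_S=\prod_{v\in S}k_v$. Haar measures are chosen so that $\operatorname{vol}(k_S/\mathcal O_S)=1$, and $\operatorname{vol}\mathcal O_v=1$ for $v\notin S_0$. For $b>0$, let $[b]\in k_S^\times$ have archimedean components $b^{1/D}$ and other components $1$.

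Implied constants may depend on the fixed data, on $S$ and on $\varepsilon$. We write $o_S(1)$ for a quantity independent of $B$ that tends to zero as $S$ exhausts the places.

Let $V$ be a free $\mathcal O_S$-module of rank $N$ with norms at the places of $S$. At the other places we use the norms defined by $V$. Put $h(e)=\prod_v\|e\|_v$, and put $\operatorname{cov}V=h(e_1\wedge\dots\wedge e_N)$ for a basis $(e_i)$. A *box* is a product of balls over $v\in S$, and its *size* is the product of the radii. We use two standard facts.

**(G1)** If $h(e)\ge\mu$ for all $e\neq0$, then a box of size $\rho$ contains $\ll(1+\rho/\mu)^N$ points of $V$. Moreover, $\min_{e\ne0} h(e)\ll(\operatorname{cov}V)^{1/N}$.

**(G2)** Let $\mathfrak B$ be a box with respect to arbitrary norms, and let $\mathfrak B^\circ$ be its polar. The Poisson formula gives
$$\#(V^\vee\cap\mathfrak B^\circ)\asymp\#(V\cap\mathfrak B)\operatorname{cov}V/\operatorname{vol}\mathfrak B .$$
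Bounded dilations change these numbers by bounded factors.

**Theorem A** ([CT, Theorem 1.1 and Corollary 1.2]; [Li, Main theorem] gives a larger half-plane). *For every number field $k'$, the function $\zeta_{k'}(z)$ has no zeros with $\operatorname{Re}z>31/32$.*

Put $\delta=1/40$. Littlewood's argument (the Borel–Carathéodory and three circles theorems) then gives, for fields $k'$ of bounded degree,
$$\big((z-1)\zeta_{k'}(z)/z\big)^{\pm1}\ll\big(|\operatorname{disc}k'|\,(2+|z|)\big)^\varepsilon\qquad(\operatorname{Re}z\ge1-\delta).\tag{1}$$

Let $K$ be the canonical bundle of $C$. Twisting $\Lambda$ by a square changes neither $M$ nor $\mathcal T$, so we may assume that $n=\deg\Lambda\ge10^5g^2D$. We put
$$r=n-2g+2,\qquad \beta=\frac1{1000g},\qquad u_0=B^{1/(2r)},$$
where $B$ is large. Note that $\beta r\ge 8g$.

Let $X$ be the smooth projective model of $C$ over $\mathcal O_S$. Its fibre $X_v$ is defined over a field of $q_v$ elements. We have $\operatorname{Pic}X=\operatorname{Pic}C$. For a finite subscheme $Z\subset X$, let $|Z|$ be the order of $\mathcal O_Z$. The determinant of cohomology is denoted by $\lambda$.

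## 3. Vector bundles on an arithmetic surface

### 3.1. Heights

A stable bundle $E$ with determinant $\Lambda$ has $h^1(E)=0$ and $h^0(E)=r$. Since $r$ is odd, there is a universal bundle $\mathcal U$ on $C\times M$. Write $\det\mathcal U=\Lambda\boxtimes\Phi$, and let $W$ be the direct image of $\mathcal U$ on $M$. The geometric Picard group of $M$ is $\mathbb Z$, and $\omega_M^{-1}$ is twice a generator [Ra]. The Grothendieck–Riemann–Roch theorem gives
$$\omega_M^{-1}\simeq\Phi^{2r}\otimes(\det W)^{-4}.\tag{2}$$
Fix smooth metrics on $\Phi$ and $W$ at the places of $S_0$, and use the integral models elsewhere. Then (2) defines the height $H$ on $M(k)$ and measures $\tau_v$ on $M(k_v)$.

**Definition 1.** A *model* of $x\in M(k)$ is a vector bundle $\mathcal E$ on $X$ with generic fibre $E\simeq\mathcal U_x$, taken up to isomorphism. It is *minimal* if all its fibres are stable. It is *exceptional* if $x\in\mathcal T$.

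Choose $\varphi:\det\mathcal E\simeq\Lambda$; it is unique up to a unit. An isomorphism $j:E\to\mathcal U_x$ together with $\varphi$ gives an element $\varphi_j\in\Phi_x$. For $v\in S$ we norm the sections of $E$ by
$$\|e\|_v=\|je\|_v\,\|\varphi_j\|_v^{-1/2}.\tag{3}$$
This does not depend on $j$. The number
$$H(\mathcal E)=\big(\operatorname{cov}\lambda(\mathcal E)\big)^4=\big(\operatorname{cov}H^0(X,\mathcal E)\cdot|H^1(X,\mathcal E)|\big)^4$$
does not depend on $\varphi$. Every $x$ has a unique minimal model, and its height is $H(x)$.

**Proposition 1.** *Every model of $x$ satisfies $H(\mathcal E)=H(x)\,\mathrm N\mathfrak a^2$ for an ideal $\mathfrak a\subset\mathcal O_S$, which is trivial only for the minimal model. In particular, $H(\mathcal E)\gg1$. The sum of $|H^1(X,\mathcal E)|$ over the models with a given $\mathfrak a$ is at most a number $n_{\mathfrak a}$, which is independent of $x$ and satisfies*
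$$\sum_{\mathfrak a\ne(1)}n_{\mathfrak a}\,\mathrm N\mathfrak a^{-2}=o_S(1).$$

**Proof.** We work at one place $v\notin S$ and put $q=q_v$. Call $\deg E-2\deg L$ the *index* of a line subbundle $L\subset E$. In our situation it is odd.

Suppose that $\mathcal E|_{X_v}$ is unstable, with destabilizing quotient $Q$ of degree $(n-t)/2$, where $t\ge1$. Put $\mathcal E'=\ker(\mathcal E\to Q)$. Then $Q$ is a subbundle of index $t$ in $\mathcal E'|_{X_v}$, and $\mathcal E$ is recovered from $\mathcal E'$ and this subbundle. Passing to $\mathcal E'$ multiplies $\operatorname{cov}\lambda$ by $q^{\chi(Q)-r/2}=q^{-t/2}$, where the term $r/2$ comes from (3). Hence $H(\mathcal E)=q^{2t}H(\mathcal E')$. Also
$$|H^1(\mathcal E)|\le q^{h^1(Q)}|H^1(\mathcal E')|,\qquad h^1(Q)\le\max(0,t/2-11).$$
By Langton's theorem [La], this process ends with a stable fibre.

It remains to count the subbundles of index $t$ in a bundle $F$ of degree $n$ on $X_v$. Two distinct ones meet in a divisor of degree $t$. So such a subbundle is determined by its $t$-jet at a rational point, and there are at most $(q+1)q^t$ of them.

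For $t=1$ we need better bounds. If $F$ is unstable, such a subbundle splits the Harder–Narasimhan filtration. The splittings form a torsor under the sections of a line bundle of degree one, so there are at most $q$ of them.

Let $F$ be stable and $t=1$. Distinct subbundles $L_1,L_2$ are not isomorphic, since otherwise some linear combination of the two inclusions would have a zero. A third subbundle $L$ satisfies $LL_i\simeq(\det F)(-x_i)$ for points $x_i$, so that $\mathcal O(x_1-x_2)\simeq L_2L_1^{-1}$. As $g\ge2$, this leaves at most two choices of $x_1$. Hence there are at most four subbundles.

Give a step the weight $q^{h^1(Q)-2t}$. The first step away from the stable fibre has total weight $O(q^{-2})$, and each later step has total weight $O(q^{-1})$. So the required sum is at most $\prod_{v\notin S}(1+O(q_v^{-2}))-1$. ∎

### 3.2. Line subbundles

Let $2-2g\le d<n/2$, and suppose that $C$ has a line bundle of degree $d$. Put
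$$t=n-2d,\qquad N=t+g-1.$$
On $P=\operatorname{Sym}^{4g-4}C$, a twist of the universal divisor gives a family $(L_p)_{p\in P}$ that contains every line bundle of degree $d$ on $C$. We fix one representative $p\in P(k)$ for each isomorphism class. The bundle $\mathcal O$ is represented by the *trivial family* $P=\operatorname{Spec}k$.

Spaces of sections in a projective family are normed as follows. Multiplication by a power of a fixed differential embeds them in the fibres of a vector bundle, on which we choose metrics. By compactness, bilinear operations on sections are bounded. Moreover, $\|\ell e\|\asymp\|\ell\|\,\|e\|$ when $\ell$ is a section of a line bundle. The norms on sections of twists of $E$ are normalized as in (3).

Let $l$ be the first Chern class of the family, and let $\pi:C\times P\to P$ be the projection. In $\operatorname{Pic}(P)_{\mathbb Q}$ put
$$\kappa=\frac{\pi_*(l\cdot K)}{2g-2},\qquad\gamma=-\pi_*(l^2-l\cdot\Lambda)-t\kappa .$$
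We write $\kappa=\kappa(p)$ and $\gamma=\gamma(p)$ also for the corresponding multiplicative heights. For the trivial family both equal $1$. Put
$$A_p=H^0(K\Lambda L_p^{-2}),\qquad V_p=H^1(L_p^2\Lambda^{-1})=A_p^\vee .$$
These spaces have dimension $N$.

**Lemma 1.**

1. *We have $\gamma\gg1$, and there are $\ll B^\varepsilon$ representatives with $\gamma\le B^{O(1)}$.*
2. *We have $\operatorname{cov}\big(\lambda(L_p)\lambda(\Lambda L_p^{-1})\big)\asymp\gamma\kappa^t$ and $\operatorname{cov}A_p\asymp\gamma^2\kappa^{2N}$.*
3. *Fix a line bundle $F$ and integers $j,j'$. Let $\ell$ be a nonzero section of $F\otimes L_p^j\otimes L_{p'}^{j'}$. Then $h(\ell)\kappa(p)^j\kappa(p')^{j'}$ is comparable to an ample height of $\operatorname{div}\ell$ on a symmetric power of $C$. In particular, it is $\gg1$.*

**Proof.** The class $\gamma$ does not change when the family is twisted by a line bundle from $P$. So it is the pullback of a class on $\operatorname{Pic}^d$, and this class is numerically twice the theta divisor. The Mordell–Weil theorem gives 1.

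By Grothendieck–Riemann–Roch, the two determinant bundles in 2 have classes $-\gamma-t\kappa$ and $-2\gamma-2N\kappa$.

For 3, consider the projective scheme of triples $(p,p',[\ell])$. The norm of $K$ along the universal divisor has class $(2g-2)(\mathcal O(1)+j\kappa+j'\kappa')$. It is the pullback of an ample class on the symmetric power. ∎

Let $Y$ be the variety of quadruples $y=(p,E,\varphi,s)$, where $E$ is stable, $\varphi:\det E\simeq\Lambda$, and $s:L_p\to E$ is nonzero. It is a $\mathbb G_m$-torsor over a projective scheme. Hence the function $\nu_v(y)=\|s\|_v^2$ is proper on $Y(k_v)$.

On the open set $Y^0$ where $s$ has no zeros, the complex
$$L_p\xrightarrow{\ s\ }E\xrightarrow{\ \varphi(s\wedge\cdot)\ }\Lambda L_p^{-1}\tag{4}$$
is an extension, with a class $\xi\in V_p$. We identify $Y^0$ with the set of pairs $(p,\xi)$ that give stable extensions. Then $\nu_v(a\xi)=\nu_v(\xi)/|a|_v$. The extension gives an isomorphism $\mathrm{Res}:\lambda(E)\to\lambda(L_p)\lambda(\Lambda L_p^{-1})$. The function
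$$m_v=\nu_v^{t/2}/\|\mathrm{Res}\|_v$$
is invariant under $\xi\mapsto a\xi$. We write $\nu_S$ and $m_S$ for the products over $S$.

A *pair* $(\mathcal E,L)$ is a model together with a line subbundle $L\subset E$ of degree $d$. Saturating $L$ in $\mathcal E$, we obtain a finite subscheme $Z\subset X$ and an exact sequence
$$0\to L_p\xrightarrow{\ s\ }\mathcal E\to I_Z\Lambda L_p^{-1}\to0 .\tag{5}$$
Put $u(\mathcal E,L)=h(s)^2/\kappa(p)^2$.

**Proposition 2.** *For every pair,*
$$H(\mathcal E)^{1/4}\asymp|Z|\,m_S\,\gamma\,u(\mathcal E,L)^{-t/2}.\tag{6}$$
*For the trivial family the metrics can be normalized so that equality holds.*

*Let $i\in\{0,1\}$, let $\deg L_p\ge0$, and let $e:L_p\to E\otimes K^i$ be nonzero, with image spanning $L'\otimes K^i$. Then $h(e)^2/\kappa(p)^2\gg u(\mathcal E,L')$.*

**Proof.** By (5), the product of the norms of $\mathrm{Res}$ outside $S$ is $|Z|^{-1}$. The product formula and Lemma 1(2) give (6). For the last assertion, write $e=s'\circ\ell$, where $s':L_{p'}\simeq L'\subset E$, and apply Lemma 1(3) to $\ell$. ∎

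## 4. Finite subschemes and the Poisson formula

### 4.1. Places outside $S$

Call $Z$ *simple* if it consists of rational points of distinct fibres. Call it *squarefull* if its part over each $v$ is empty or has order at least $q_v^2$. Every $Z$ is uniquely a union $Z_1\sqcup Z_2$ of a simple and a squarefull subscheme lying over disjoint sets of places.

**Lemma 2.** *There are $\ll T^{2+\varepsilon}$ subschemes with $|Z|\le T$, and $\ll T^{3/2+\varepsilon}$ of them are squarefull. Let $\ell\in H^0(X,K\Lambda L_p^{-2})$ be nonzero, with content $\mathfrak c$. Then $\ll T^{1+\varepsilon}\,\mathrm N\mathfrak c^\varepsilon$ of these subschemes lie in $\operatorname{div}\ell$.*

**Proof.** The ideal zeta function of a two-dimensional regular local ring with residue field $\mathbb F_Q$ is $\prod_{i\ge1}(1-Q^{i-1-iz})^{-1}$ [Lu]. At $z=1+\varepsilon$ it equals $1+O(Q^{-1-\varepsilon})$. The product over the closed points of one fibre is therefore $O_\varepsilon(1)$. Hence there are $\ll\mathrm N\mathfrak a^{1+\varepsilon}$ subschemes with a given norm ideal $\mathfrak a$, which gives the first two bounds. For the third, note that a fibre not contained in $\operatorname{div}\ell$ meets it in $O(1)$ points. ∎

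Put
$$\mathsf E(Z)=\operatorname{Ext}^1_X(I_Z\Lambda L_p^{-1},L_p),\qquad \mathsf A(Z)=H^0(X,I_ZK\Lambda L_p^{-2}).$$
Let $d\xi$ be the Haar measure on $V_p\otimes k_S$ for which $\mathsf E(\emptyset)$ has covolume one.

**Proposition 3 (Poisson formula).** *The map $\mathsf E(Z)\to V_p$ has image $\mathsf A(Z)^\vee$ and a kernel of order $|Z|/[\mathsf A(\emptyset):\mathsf A(Z)]$. For every Schwartz–Bruhat function $f$ on $V_p\otimes k_S$,*
$$\sum_{\xi\in\mathsf E(Z)}f(\xi)=|Z|\sum_{\ell\in\mathsf A(Z)}\hat f(\ell).$$

**Proof.** Duality for $X\to\operatorname{Spec}\mathcal O_S$ gives the exact sequence
$$0\to\operatorname{Ext}^1_{\mathcal O_S}\big(H^1(X,I_ZK\Lambda L_p^{-2}),\mathcal O_S\big)\to\mathsf E(Z)\to\mathsf A(Z)^\vee\to0.$$
Since $t>0$, we have $H^1(X,K\Lambda L_p^{-2})=0$. So the group $H^1$ in this sequence is the cokernel of $\mathsf A(\emptyset)\to\mathcal O_Z$. Now apply the Poisson formula to the lattice $\mathsf A(Z)^\vee$. ∎

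### 4.2. Places in $S$

The next lemma provides a substitute for finite subschemes at the remaining places.

**Lemma 3.** *Let $v\in S$, and let $\mathcal K\subset Y(k_v)$ be compact. Then $m_v\gg1$ on $\mathcal K\cap Y^0$. To the points $y=(p,\xi)$ of this set one can attach norms $\|\cdot\|_y$ on $A_p\otimes k_v$ with the following properties, uniformly in $y$.*

1. *We have $\|\ell\|\ll\|\ell\|_y$ and $|\xi(\ell)|\ll\|\ell\|_y$. The unit ball of $\|\cdot\|_y$ has volume $\gg1/m_v(y)$.*
2. *If $\xi(\ell)=0$, then $\ell=\varphi(s\wedge e)$ for some $e\in H^0(EKL_p^{-1})$ with $\|e\|\ll\|\ell\|_y$.*
3. *For given $p$ and $R$, the points with $R\le m_v<2R$ fall into $\ll R^{1+\varepsilon}$ classes, within each of which the norms are uniformly equivalent.*
4. *If $\eta\in V_p\otimes k_v$ lies in a sufficiently small fixed ball, then $\xi+\eta$ lies in $Y^0$ and in a fixed compact subset of $Y(k_v)$, and $m_v(\xi+\eta)\ll m_v(\xi)$.*

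**Proof.** It suffices to work near one point $y_0\in\mathcal K$. Let $\Gamma_0$ be the zero divisor of $s$ at $y_0$, and let $j$ be its degree. Choose a nowhere vanishing section $s'$ of a high twist of $E$, depending analytically on $y$. Put $f=\varphi(s\wedge s')$ and $\Gamma=\operatorname{div}f$. For a general choice of $s'$, the divisor $\Gamma$ at $y_0$ is the sum of $\Gamma_0$ and a divisor disjoint from $\Gamma_0$.

On $\Gamma$ we can write $s=bs'$. Filter (4) by the subbundle spanned by $s'$. This shows that (4) is quasi-isomorphic to multiplication by $b$ between two line bundles on $\Gamma$. Also, $s'/f$ is a rational splitting of (4), with polar part $s/(bf)$. Therefore
$$m_v\asymp|\det b|^{-1}\gg1,\qquad\xi(\ell)=\pm\sum_{x\in\Gamma}\operatorname{res}_x\frac{\ell}{bf}.$$
Put $\|\ell\|_y=\max\big(\|\ell\|,\ \|b^{-1}\ell|_\Gamma\|\big)$. Restriction to $\Gamma$ and multiplication by $b$ are bounded operators, and 1 follows.

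If $\xi(\ell)=0$, there is $\omega\in H^0(K(\Gamma))$ with polar part $-\ell/(bf)$ and with norm $\ll\|\ell\|_y$. Then $e=\ell s'/f+\omega s$ is regular and satisfies 2.

We prove 3. The case $j=0$ is trivial. Choose a rational function $z$ that is étale at $\Gamma_0$ and separates its geometric points. Let $F_0(z)$ be the monic polynomial of $\Gamma_0$. Let $\mathcal A$ be the Banach algebra of series $\sum a_i(z)F_0^i$ with $\deg a_i<j$ and $\sum\|a_i\|c^i<\infty$, for a small $c>0$. Its elements are analytic functions near $\Gamma_0$, where we trivialize all bundles. Division with remainder by monic polynomials close to $F_0$ is uniformly bounded on $\mathcal A$.

Write $f$ as a unit times a monic polynomial $F$ of degree $j$. Let $G$ be the remainder of $b$ modulo $F$. Put
$$\|a\|_{F,G}=\inf\{\|a_1\|+\|a_2\|:\ a=a_1F+a_2G\ \text{ in }\mathcal A\}.$$
Then $\|\ell\|_y\asymp\|\ell\|+\|\ell\|_{F,G}$. On polynomials of degree $<j$, the unit ball of $\|\cdot\|_{F,G}$ has volume $\asymp|\operatorname{res}(F,G)|\asymp1/m_v$, where $\operatorname{res}(F,G)$ is the resultant.

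Let $\mathfrak N(F,G)$ be the set of pairs
$$\big(F+(a_1G\bmod F),\ \ G+(a_2G\bmod F)\big),$$
where $a_1,a_2$ run over small polynomials of degree $<j$. This set has volume $\asymp R^{-2}$. Each of its members is obtained from $(F,G)$ by a matrix over $\mathcal A$ close to the identity. So it defines an equivalent norm, and it has resultant $\asymp1/R$.

On the other hand, bounded pairs with resultant $\ll1/R$ form a set of volume $\ll R^{-1+\varepsilon}$. Indeed, for separable $F$ the resultant is the norm of $G$ in the étale algebra $k_v[z]/F$. Hence
$$\int|\operatorname{res}(F,G)|^{-1+\varepsilon}dG\ll|\operatorname{disc}F|^{-1/2}.$$
The right side is locally integrable in $F$. This is because the characteristic polynomial map, on each of the finitely many étale algebras of degree $j$, has Jacobian $\asymp|\operatorname{disc}F|^{1/2}$.

A maximal disjoint family of the sets $\mathfrak N(F,G)$ therefore has $\ll R^{1+\varepsilon}$ members. Every other such set meets one of them. This gives the classes in 3.

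For 4, choose a divisor $\Sigma$ of large degree disjoint from $\Gamma_0$. Every small $\eta$ is represented by a small polar part $\alpha$ along $\Sigma$. Reglue $E$ near $\Sigma$ by the unipotent automorphism $e\mapsto e+\alpha\,\varphi(s\wedge e)s$. This preserves $s$ and $\varphi$, and changes $\xi$ by $\pm\eta$. It gives an analytic family, which is stable for small $\alpha$, for all $y$ near $y_0$. The pair $(E,s)$ is unchanged near $\Gamma_0$, and there the coordinates of $s$ generate the ideal $(F,G)$. So the norm $\|\cdot\|_{F,G}$, and with it $m_v$, changes by a bounded factor. ∎

### 4.3. Cells

Fix $d$ and $u$, and consider the pairs with
$$H(\mathcal E)\le B,\qquad u\le u(\mathcal E,L)<2u.\tag{7}$$
Put $a=[u\kappa(p)^2]$. The sequence (5) gives an element $\xi\in\mathsf E(Z)$, which determines the pair. By the $S$-unit theorem we can choose $\varphi$ so that $a\xi$ lies in a fixed compact subset of $Y(k_S)$.

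**Definition 2.** A *cell* consists of a representative $p$, a subscheme $Z$ and, for every $v\in S$, a power of two $R_v$ and one of the corresponding classes of Lemma 3(3). We put $R=\prod_vR_v$.

Every pair (7) belongs to a cell, namely the one containing $a\xi$. By (6), this cell satisfies
$$|Z|R\ll m_p:=B^{1/4}u^{t/2}/\gamma .$$
In particular $u\gg B^{-1/(2t)}$. If $u\le B$, only $\ll B^\varepsilon$ points $p$ occur.

Choose a point $y_v$ in each class of the cell. Let $\theta$ be the number of $\ell\in\mathsf A(Z)$ with $\|\ell\|_{y_v}\le|a|_v$ for all $v\in S$. By Lemma 3, the classes $\xi$ of the pairs in the cell lie in a bounded dilation of the polar of this box. Proposition 3, Lemma 1(2) and (G2) show that the cell contains
$$\ll m_p\,\gamma^2u^{-N}\theta\tag{8}$$
pairs. We also record the identities
$$m_p^3\gamma^2u^{-N}=B^{3/4}u^{r/2-d}/\gamma,\qquad m_p^2\gamma^2=B^{1/2}u^t.\tag{9}$$

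## 5. Summation over simple subschemes

In this section
$$0\le d<2g-2,\qquad u_0^{1-\beta}\le u\ll u_0^{1+\beta}.\tag{10}$$
In this range
$$u^{t/2}\ge B^{1/6},\qquad u^N\ge B^{1/3},\qquad B^{1/2}u^t\ll B^{3/4+\beta/2}u^{r/2}.\tag{11}$$

Fix $p$, a squarefull subscheme $Z_2$ and a point $\xi_0\in V_p\otimes k_S$. Let $w(\xi,b)$ belong to a bounded family of smooth compactly supported functions on $(V_p\otimes k_S)\times\mathbb R_{>0}$. At finite places this means that the functions are uniformly locally constant. Put
$$I(T)=\sum_{Z_1}\ \sideset{}{^*}\sum_{\xi\in\mathsf E(Z_1\sqcup Z_2)}w\big(a\xi-\xi_0,\ |Z_1|/T\big).$$
Here $Z_1$ runs over the simple subschemes lying over places other than those of $Z_2$. The star means that $\xi$ does not come from a smaller $Z_1$. Equivalently, the extension is locally free at the points of $Z_1$.

**Proposition 4.** *Suppose that every $\xi$ with $w(\xi-\xi_0,\cdot)\ne0$ lies in $Y^0$ and in a fixed compact subset of $Y(k_S)$, and satisfies $|Z_2|\,m_S(\xi)\,\gamma\ll B^{4\beta}$. Then, for $1\ll T\le B$,*
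$$I(T)=c(Z_2)\frac{|Z_2|\,T^3}{(u\kappa^2)^N}\iint w(\xi,b)\,b^2\,db\,d\xi+O\Big(\gamma^2|Z_2|\big(T^{3-\delta}u^{-N}+T^2B^{-1/300}\big)\Big).$$
*Here $0<c(Z_2)\le c(\emptyset)=(1+o_S(1))\,c_S$, where $c_S=\operatorname{Res}_{z=1}\zeta_k^S(z)$.*

**Proof.** By Proposition 3 and inclusion–exclusion,
$$\sideset{}{^*}\sum_{\xi}f(\xi)=|Z_2|\sum_{\ell\in\mathsf A(Z_2)}\hat f(\ell)\prod_{x\in Z_1}\big(q_x\mathbf 1_{\ell(x)=0}-1\big),$$
where $q_x$ is the order of the residue field of $x$. Let $n_v(\ell)$ be the number of rational points of $X_v$ at which $\ell$ vanishes. Mellin inversion gives
$$I(T)=\frac{|Z_2|}{(u\kappa^2)^N}\sum_{\ell\in\mathsf A(Z_2)}\frac1{2\pi i}\int_{(4)}\tilde w(\ell/a,z)\,D_\ell(z)\,T^z\,dz,$$
$$D_\ell(z)=\prod_{v\notin S,\ v\nmid Z_2}\Big(1+\big(q_vn_v(\ell)-\#X_v(\mathbb F_{q_v})\big)q_v^{-z}\Big).$$
Here $\tilde w$ is the Fourier–Mellin transform of $w(\cdot-\xi_0,\cdot)$, and it is entire in $z$. On vertical strips it is bounded by $\gamma^2\kappa^{2N}$ times a rapidly decreasing function of $\ell/a$ and $\operatorname{Im}z$, uniformly in $\xi_0$.

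*The term $\ell=0$.* By the Weil bound, $D_0(z)$ is $\zeta_k^S(z-2)$ times an Euler product that converges absolutely for $\operatorname{Re}z>5/2$. Let $c(Z_2)$ be its residue at $z=3$. It has the stated properties. Moving the contour to $\operatorname{Re}z=3-\delta$ gives the main term and the first error term.

*The terms $\ell\neq0$.* Put $u(\ell)=\kappa^{-2}\prod_{v\in S}\|\ell\|_v$. By Lemma 1(3), the norm of the content of $\ell$ is $\ll u(\ell)$, and the height of $\operatorname{div}\ell$ is $\ll u(\ell)$.

Let $k_1,\dots,k_j$ be the residue fields of the zeros of $\ell$ on $C$. Their degrees are bounded, and their discriminants are $\ll u(\ell)^{O(1)}$. Outside a set of primes whose norms have product $\ll u(\ell)^{O(1)}$, the number $n_v(\ell)$ is the total number of primes of degree one above $v$ in these fields. Hence $D_\ell(z)$ is equal to
$$\zeta_k(z-1)^{-1}\prod_i\zeta_{k_i}(z-1)$$
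times a function holomorphic for $\operatorname{Re}z>3/2$. For $\operatorname{Re}z\ge2-\delta$ this function is $\ll u(\ell)^{\delta+\varepsilon}|Z_2|^\varepsilon$. The exponent $\delta$ comes from the primes dividing the content.

By (1), the only possible pole of $D_\ell$ in this half-plane is at $z=2$, and its order is bounded. Away from this pole, $D_\ell(z)\ll u(\ell)\,|z|\,B^\varepsilon$. By (G1), the sum of $u(\ell)$ against a rapidly decreasing function of $\ell/a$ is $\ll u^{N+1}$. Moving the contours to $\operatorname{Re}z=2-\delta$, we find that the terms $\ell\ne0$ contribute
$$T^2\,\Pi(\log T)+O\big(\gamma^2|Z_2|\,T^{2-\delta}uB^\varepsilon\big),\tag{12}$$
where $\Pi$ is a polynomial of bounded degree that does not depend on $T$.

*The polynomial $\Pi$.* Take a nonzero term of $I(T)$. The double dual of the corresponding extension is a model of a point of $M(k)$, and its zero scheme is contained in $Z_1\sqcup Z_2$. Proposition 1 and (6) give
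$$1\ll|Z_1|\,B^{4\beta}u^{-t/2}.$$
By (11), it follows that $I(T)=0$ for $T\le2B^{1/7}$.

Compare this with the expansion just obtained, for $B^{1/7}\le T\le2B^{1/7}$. Since $u\ll B^{1/r}$, we get
$$\Pi(\log T)\ll\gamma^2|Z_2|\big(B^{1/7-1/3}+uB^{-1/280+\varepsilon}\big)\ll\gamma^2|Z_2|\,B^{-1/290}.$$
Thus a polynomial of bounded degree satisfies this bound on an interval of length $\log2$. By interpolation, it satisfies the same bound for all $1\ll T\le B$, up to a power of $\log B$.

So (12) is $O(\gamma^2|Z_2|T^2B^{-1/300})$ for $B^{1/7}\le T\le B$. For smaller $T$ we have $I(T)=0$, and the main term is absorbed by the error term. ∎

## 6. Bundles with small sections

### 6.1. A first estimate

**Proposition 5.** *For $u\le B$, the number of pairs (7) is*
$$\ll B^\varepsilon\big(B^{3/4}u^{r/2-d}+B^{1/2}u^t\big).$$
*The second term can be omitted if $u\le u_0^{1-\beta}$, or if $u\ll u_0$ and $d\ge2g-2$.*

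**Proof.** Fix $p$, and sum (8) over the cells. By Lemmas 2 and 3(3) there are $\ll m_p^2B^\varepsilon$ cells. So the vector $\ell=0$ gives the first term, by (9).

By Lemma 1(3) and (G1), there are $\ll u^N$ nonzero $\ell\in\mathsf A(\emptyset)$ with $\|\ell\|_v\ll|a|_v$ for $v\in S$. Their contents have norm $\ll u$. By Lemmas 2 and 3(3), each of them is counted in $\ll m_pB^\varepsilon$ cells. This gives the second term.

The ratio of the second term to the first is $u^{r/2+2g-2-d}/u_0^{r/2}$, and the last assertion follows. ∎

**Definition 3.** A model $\mathcal E$ is *balanced* if $u(\mathcal E,L)>u_0^{1-3\beta}$ for every line subbundle $L$ of degree at least $2-2g$.

**Corollary 1.** *There are $\ll B^{1-\beta/2+\varepsilon}$ non-exceptional unbalanced models with $H(\mathcal E)\le B$.*

**Proof.** Apply Proposition 5 to dyadic values $u\le u_0^{1-3\beta}$ and to $t\ge g$. If $r/2-d>0$, the bound is at most $B^{1-\beta/2+\varepsilon}$. Otherwise we use $u\gg B^{-1/(2t)}$ and $r/2-d=t/2-g+1$. The bound is then $B^{1/2+(g-1)/(2t)+\varepsilon}\le B^{1-1/(2g)+\varepsilon}$. ∎

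### 6.2. The critical range

**Proposition 6.** *Assume (10).*

1. *The number of pairs (7) with $\mathcal E$ balanced and $|Z_2|R\gamma\gg B^{4\beta}$ is $\ll B^{3/4-\beta/2+\varepsilon}u^{r/2}$.*
2. *The number of pairs (7) with $|Z_2|R\gamma\le B^{4\beta}$ is $\ll B^{3/4+\varepsilon}u^{r/2}$.*

**Proof.** 1. Suppose that a cell contains a pair with $\mathcal E$ balanced, and let $\xi$ be its class. We bound $\theta$ for this cell. The connecting map $\mathsf A(Z)\to H^1(X,K)=\mathcal O_S$ of the sequence
$$0\to K\to\mathcal EKL_p^{-1}\to I_ZK\Lambda L_p^{-2}\to0$$
is $\pm\xi$. By Lemma 3(1), it takes $O(1)$ values on the vectors counted by $\theta$. Taking differences, we may assume that $\xi(\ell)=0$.

Then $\ell$ lifts to $H^0(X,\mathcal EKL_p^{-1})$. By Lemma 3(2), it also has lifts over $k_v$, $v\in S$, of norm $\ll|a|_v^{1/2}\asymp\|s\|_v$. The lattice $H^0(X,K)$ is cocompact in $H^0(K)\otimes k_S$. So there is an integral lift satisfying the same bounds.

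These lifts lie in a box of size $\ll u^{1/2}\kappa$, in a module of rank at most $r+4g$. By Proposition 2, the nonzero elements of this module have height $\gg u_0^{(1-3\beta)/2}\kappa$. By (G1),
$$\theta\ll u_0^{2\beta(r+4g)}\le B^{3\beta/2}.$$

For given $p$, $Z_2$ and $(R_v)$, there are $\ll B^\varepsilon m_p^2|Z_2|^{-2}R^{-1}$ cells. Since $R\gg1$ and $\gamma\gg1$, we have
$$|Z_2|^{-2}R^{-1}\gamma^{-1}\ll B^{-2\beta}|Z_2|^{-3/2}.$$
Now (8), (9) and Lemma 2 give the assertion.

2. Fix $p$, $Z_2$ and $(R_v)$. By Lemma 3(1), each product of classes lies in a box of volume $\ll R$ that contains a ball of radius $\gg1$. So all the relevant points $a\xi$ are covered by $\ll R^{2+\varepsilon}$ small balls of fixed radius, centred at such points.

Majorize each ball by a function $w\ge0$ supported in a slightly larger ball. By Lemma 3(4), Proposition 4 applies. We use it for dyadic $T\ll m_p/(|Z_2|R)$ and obtain
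$$\ll B^\varepsilon\gamma^2\big(m_p^3u^{-N}|Z_2|^{-2}+m_p^2B^{-1/300}|Z_2|^{-1}\big)$$
pairs. Sum over $|Z_2|\ll B^{4\beta}$, over $(R_v)$ and over $p$. By (9), (11) and Lemma 2, the result is
$$\ll B^{3/4+\varepsilon}u^{r/2}\big(1+B^{5\beta/2-1/300}\big).$$
Finally, $5\beta/2<1/300$. ∎

### 6.3. The smallest section

Let $H(\mathcal E)\le B$, and let $\mu(\mathcal E)$ be the least height of a nonzero section. Choose a section of this height. It spans a subbundle $L$ of some degree $d(\mathcal E)\ge0$. Put $u(\mathcal E)=u(\mathcal E,L)$. By Proposition 2 and (G1),
$$u(\mathcal E)\ll\mu(\mathcal E)^2\ll u_0 .$$
Put $\rho=u_0^{(1+\beta)/2}$. Call $\mathcal E$ *degenerate* if $u(\mathcal E)^{d(\mathcal E)}<\rho^{-1/(2D)}$. A balanced model is not degenerate.

**Proposition 7.** *There is $\eta>0$ such that the following two sums, taken over non-exceptional models with $H(\mathcal E)\le B$, are $\ll B^{3/4-\eta}\rho^r$:*

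1. *the sum of $(\rho/\mu(\mathcal E))^{r-1/D}$ over the non-degenerate models;*
2. *the sum, over the degenerate models, of the number of integral sections that have no zeros on $C$ and lie in a box of size $\ll\rho$.*

**Proof.** Consider the models with $d(\mathcal E)=d$ and $u(\mathcal E)\asymp u$. By Propositions 5 and 6 and Corollary 1, their number is
$$\ll B^{3/4+\varepsilon}u^{r/2}\max(1,u^{-d}).\tag{13}$$
Their contribution to the first sum is therefore
$$\ll B^{3/4+\varepsilon}\rho^r\,(u^{1/2}/\rho)^{1/D}\max(1,u^{-d}).$$
For $u\ge1$ this saves a factor $u_0^{\beta/(2D)}$. For $u<1$ it saves $\rho^{1/(2D)}$, by non-degeneracy.

Let $\mathcal E$ be degenerate, so that $d\ge1$ and $u<1$. A section without zeros does not lie in $L$. So its image in $H^0(\Lambda L_p^{-1})$ is nonzero, and this image lies in a box of size $\ll\rho u^{1/2}\kappa$. By Lemma 1(3), there are no such sections unless $\rho u^{1/2}\gg1$.

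Put $i=h^1(L)$. By (G1), applied to the images and to $H^0(L)$, the number of sections is
$$\ll(\rho u^{1/2})^{n-d-g+1}(\rho u^{-1/2})^{d-g+1+i}\ll\rho^{r+2i}u^{t/2}.$$
By (13), the contribution to the second sum is
$$\ll B^{3/4+\varepsilon}\rho^{r}\cdot\rho^{2i}u^{t-g+1}.$$
We have $t\ge g$ and $u\ll\rho^{-1/(2Dd)}$, which gives a power saving if $i=0$. If $i>0$, then $d\le2g-2$ and $i\le g$. In this case
$$u^{t-g+1}\ll\rho^{-(n-5g)/(4Dg)}\le\rho^{-2g-1},$$
by the choice of $n$. ∎

## 7. The mass formula

### 7.1. Measures

Put $\tau_S=c_S\prod_{v\in S}\tau_v$. As $S$ grows, these measures converge to Peyre's Tamagawa measure $\tau$ on $M(\mathbb A_k)$ [Pe1].

We now use the trivial family, so that $t=n$, and we write $V=V_p$. Then $Y^0$ is a $\mathbb G_m$-torsor over an open set $\mathbb P(W)^0\subset\mathbb P(W)$, which is also an open subset of $\mathbb P(V)$. The metric on $W$ defines measures $\sigma$ on the fibres of $\mathbb P(W)(k_S)\to M(k_S)$.

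**Lemma 4.** *On $Y^0(k_S)$ we have $d\xi=m_S^3\,\nu_S^{-N}\,d^\times a\ d\sigma\prod_{v\in S}d\tau_v$, where $d^\times a$ is the Haar measure along the torsor.*

**Proof.** On $\mathbb P(W)$ consider the metrized line bundles
$$\mathcal N=\Phi(2),\qquad\mathcal D=\Phi^{n-g+1}\otimes(\det W)^{-1}(n).$$
On $\mathbb P(W)^0$, the bundle $\mathcal N$ is $\mathcal O_{\mathbb P(V)}(-1)$, with $\|\xi\|_v=1/\nu_v$. The bundle $\mathcal D$ is trivialized there by $\mathrm{Res}$, which has norm $1/m_v$. By (2), there is an isometry
$$\omega_{\mathbb P(W)}\simeq\Phi^{-2r}\otimes(\det W)^3(-r)=\mathcal N^N\otimes\mathcal D^{-3}.$$
The constant volume form on $V$ gives a second isomorphism $\omega\simeq\mathcal N^N$ on $\mathbb P(W)^0$.

The unstable extensions lie in the spans of effective divisors of degree $(n-1)/2$. So they have codimension at least $g\ge2$ in $\mathbb P(V)$. Hence the two isomorphisms differ by a constant. This constant is an $S_0$-unit if $S_0$ is large, and it disappears by the product formula. ∎

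**Lemma 5.** *The set $\mathcal T$ is thin. Let $\mathcal T_S\subset M(k_S)$ be the set of points whose reduction at every $v\in S\setminus S_0$ is the reduction of a point of $\mathcal T$. Then $\tau_S(\mathcal T_S)=o_S(1)$.*

**Proof.** The variety of stable bundles with a subbundle of index $t$ is geometrically irreducible, of dimension $2g+t-2$. For $t<g-1$ its image in $M$ is not dense. For $t=g-1$ it covers $M$ with degree $2^g$ (C. Segre; see [LN]). So $\mathcal T$ is thin.

For each of these finitely many maps, the image of the rational points omits a fixed positive proportion of the residue classes at infinitely many primes [Se, §3.6]. The second assertion follows. ∎

### 7.2. The main theorem

**Theorem 1 (mass formula).** *For every continuous function $F$ on $M(\mathbb A_k)$,*
$$\lim_{B\to\infty}\frac1B\sum_{x\in M(k)\setminus\mathcal T,\ H(x)\le B}F(x)=\frac12\int_{M(\mathbb A_k)}F\,d\tau .$$

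**Proof.** Let $F\ge0$ be a smooth function on $M(k_S)$. The map $\mathbb P(W)^0(k_S)\to M(k_S)$ is a surjective submersion with compact target. So there is a smooth compactly supported function $G\ge0$ on $\mathbb P(W)^0(k_S)$ whose fibre integral is $F$.

Choose nonnegative functions $\psi\in C_c^\infty(0,1)$ and $\chi\in C_c^\infty(\mathbb R_{>0})$, with $\int\chi(b^2)b^{r-1}db=1$. Put
$$\Psi(\mathcal E)=\sum_{[s]\in\mathbb P(H^0(E))(k)}G([s])\,\chi\big(h(s)^2/\rho^2\big),\qquad\Sigma=\sum_{\mathcal E}\psi\big(H(\mathcal E)/B\big)\Psi(\mathcal E).$$
Let $e_S$ be the volume of the norm one subgroup of $k_S^\times/\mathcal O_S^\times$.

*Step 1: summation over sections.* Represent $[s]$ by primitive integral sections. Insert a smooth partition of unity for the action of $\mathcal O_S^\times$, and remove the primitivity condition by Möbius inversion.

For each ideal $\mathfrak d$ we then count the points of a $\mathbb Z$-lattice of rank $rD$ against a dilated test function. The test functions form a bounded family, since $M(k_S)$ is compact. The radius is $\asymp(\rho/\mathrm N\mathfrak d)^{1/D}$, and the first minimum is $\gg\mu(\mathcal E)^{1/D}$. The Lipschitz principle gives the volume term, with error $O\big((\rho/(\mu(\mathcal E)\,\mathrm N\mathfrak d))^{r-1/D}\big)$. This remains true when the radius is smaller than the first minimum, since the test functions vanish near $0$.

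Summing over $\mathfrak d$, we obtain, for a model $\mathcal E$ of $x$,
$$\Psi(\mathcal E)=\frac{e_S}{\zeta_k^S(r)}\,F(x)\,\frac{|H^1(X,\mathcal E)|}{H(\mathcal E)^{1/4}}\,\rho^r+O\Big(\big(\rho/\mu(\mathcal E)\big)^{r-1/D}\Big).\tag{14}$$

*Step 2: summation over extensions.* Put $u=\rho^2$, $a=[u]$ and $m_0=B^{1/4}u^{n/2}$. Then (10) holds, with $d=0$. Choose a smooth compactly supported function $\omega\ge0$ on $\mathbb R_{>0}^S$ such that
$$\sum_{\epsilon\in\mathcal O_S^\times}\omega\big((|\epsilon|_vb_v)_v\big)=\chi\Big(\prod_vb_v\Big).$$
Put
$$w(\xi,b)=G(\xi)\ \omega\big((\nu_v(\xi))_v\big)\ \psi\big(b^4\,m_S(\xi)^4\,\nu_S(\xi)^{-2n}\big).$$
This is a smooth function with compact support in $Y^0(k_S)\times\mathbb R_{>0}$.

The classes $\xi\in\mathsf E(Z)$ attached to a given pair $(\mathcal E,[s])$ form one free orbit of $\mathcal O_S^\times$. By the equality in (6), $\Sigma$ is therefore the sum of $w(a\xi,|Z|/m_0)$ over all $Z$ and all locally free extensions $\xi\in\mathsf E(Z)$. By Lemma 4,
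$$\iint w\,b^2\,db\,d\xi=\frac14\int\psi(b)b^{-1/4}db\cdot e_S\int\chi(\nu)\nu^{r/2}\frac{d\nu}\nu\cdot\frac{\tau_S(F)}{c_S}.$$
The middle integral equals $2$. Also $m_0^3u^{-N}=B^{3/4}\rho^r$.

Let $\Sigma_1$ be the part of $\Sigma$ in which $Z$ is simple. Proposition 4, with $Z_2=\emptyset$ and $T=m_0$, together with (9) and (11), gives
$$\lim_{B\to\infty}\frac{\Sigma_1}{e_SB^{3/4}\rho^r}=(1+o_S(1))\,\frac12\,\tau_S(F)\int\psi(b)b^{-1/4}db.\tag{15}$$

Next consider the terms with $1<|Z_2|\le B^{4\beta}$. Drop the condition of local freeness along $Z_2$, and apply Proposition 4 with $T=m_0/|Z_2|$. Relative to (15), the main terms contribute at most $\sum_{Z_2\ne\emptyset}|Z_2|^{-2}=o_S(1)$. The error terms are $o(B^{3/4}\rho^r)$, as in the proof of Proposition 6(2).

By Proposition 6(1), the terms with $|Z_2|>B^{4\beta}$ and $\mathcal E$ balanced also contribute $o(B^{3/4}\rho^r)$.

*Step 3: the upper bound.* Write $\psi(b)=b^{1/4}\psi_1(b)$, and put
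$$\mathfrak M(B)=\frac1B\sum_{x\notin\mathcal T}F(x)\,\psi_1\big(H(x)/B\big).$$
Restrict $\Sigma$ to the minimal, balanced, non-exceptional models. For these $H^1(X,\mathcal E)=0$. Use (14), Proposition 7(1) and Step 2, and restore the unbalanced points by Corollary 1. We get
$$\limsup_{B\to\infty}\mathfrak M(B)\le(1+o_S(1))\,\frac12\,\tau_S(F)\int\psi_1 .\tag{16}$$
Taking $S=S_0$ and $F=1$, we find in particular that
$$\#\{x\notin\mathcal T:\ H(x)\le B\}\ll B,\tag{17}$$
with a constant independent of $S$.

*Step 4: the lower bound.* Replace $F$ by $F'=F\cdot(1-\mathbf 1_{\mathcal T_S})$. Then only non-exceptional models occur in $\Sigma$. We use the inequality $\Sigma_1\le\Sigma$.

By Proposition 7(2), the degenerate models contribute $o(B^{3/4}\rho^r)$ to $\Sigma$. To the other models we apply (14). By Proposition 7(1), the error terms are again negligible. By Proposition 1 and (17),
$$\sum_{\substack{\mathcal E\text{ non-minimal, non-exceptional}\\H(\mathcal E)\le B}}|H^1(X,\mathcal E)|\ll\sum_{\mathfrak a\ne(1)}n_{\mathfrak a}\frac{B}{\mathrm N\mathfrak a^2}=o_S(1)\,B,$$
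with a constant independent of $S$. Combining these facts with (15) and Lemma 5, we obtain
$$\liminf_{B\to\infty}\mathfrak M(B)\ge(1-o_S(1))\,\frac12\,\tau_S(F)\int\psi_1-o_S(1)\sup F.\tag{18}$$

*Step 5: conclusion.* Fix $F$ depending on finitely many places, and let $S$ grow. By (16) and (18), $\mathfrak M(B)\to\frac12\tau(F)\int\psi_1$. By (17), we can pass to the sharp cutoff $H(x)\le B$, and then to all continuous $F$ by uniform approximation. ∎

**Corollary 2 (the Manin–Peyre conjecture for $M$).** *For any adelic metric on $\omega_M^{-1}$, with height $H$ and Tamagawa measure $\tau$,*
$$\#\{x\in M(k)\setminus\mathcal T:\ H(x)\le B\}\sim\tfrac12\,\tau\big(M(\mathbb A_k)\big)\,B .$$
*The constant is the one predicted by Peyre.*

**Proof.** A change of metric multiplies the height by a positive continuous function on $M(\mathbb A_k)$, and it divides $\tau$ by the same function. So the formula follows from Theorem 1 by a partition of unity.

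The geometric Picard group is $\mathbb Z$, with trivial Galois action. By (2), its generator is defined over $k$, and $\omega_M^{-1}$ is twice this generator. Hence Peyre's factors are $\alpha(M)=1/2$ and $\#H^1(k,\operatorname{Pic}\bar M)=1$. Theorem 1 also shows that $M(k)$ is dense in $M(\mathbb A_k)$. ∎

**Remark 1.** Theorem A is not needed for the Batyrev–Manin upper bound. Propositions 1 and 5 and Corollary 1 bound the counting function by $B^{1/2+n/(2r)+\varepsilon}$. Letting $n$ grow gives $O(B^{1+\varepsilon})$.

## 8. An example

Let $Q\subset\mathbb P^5_k$ be a smooth intersection of two quadrics, and let $H_0$ be the standard height on $\mathbb P^5(k)$. Then $H_0^2$ is an anticanonical height on $Q$. Let $\tau$ be the corresponding Tamagawa measure.

**Theorem 2.** *Suppose that $Q$ contains a line defined over $k$. The number of points $x\in Q(k)$ with $H_0(x)\le T$ that lie on no $k$-line of $Q$ is asymptotic to*
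$$\tfrac12\,\tau\big(Q(\mathbb A_k)\big)\,T^2.$$
*These points are equidistributed with respect to $\tau$.*

**Proof.** Projection from the line identifies the blow-up of $Q$ along it with the blow-up of $\mathbb P^3$ along a smooth curve $C$ of genus $2$ and degree $5$. The variety $Q$ is the image of $\mathbb P^3$ under the system of cubics through $C$.

Write $\mathcal O_C(1)=K\Lambda$, so that $\deg\Lambda=3$ and $\mathbb P^3=\mathbb P(H^1(\Lambda^{-1}))$. The extension map $\mathbb P^3\dashrightarrow M$ is given by the same system of cubics [Ne, Be, Th]. Hence $Q\simeq M$ over $k$.

Under this isomorphism, the lines through $E$ correspond to the subbundles of $E$ of index one [Ne]. So $\mathcal T$ is the set of rational points on the $k$-lines. It remains to apply Theorem 1 and Corollary 2. ∎

**Remark 2.** The lines have to be removed, since each of them carries $\asymp T^2$ points. They are parametrized by a torsor under the Jacobian of $C$. Their union is Zariski dense when this Jacobian has a Zariski dense set of $k$-points.

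**Example 1.** Consider the system
$$x_0^2-4x_1^2+6x_2^2-4x_3^2+x_4^2=0,\qquad x_1^2-4x_2^2+6x_3^2-4x_4^2+x_5^2=0 .$$
It says that $x_0^2,\dots,x_5^2$ are consecutive values of a polynomial of degree at most three. The six columns of coefficients are pairwise non-proportional, so the threefold is smooth. It contains the line $x_i=a+bi$. By Theorem 2, its rational points of height at most $T$ outside the rational lines number $(c+o(1))T^2$, where $c>0$ is Peyre's constant.

## References

[Be] A. Bertram, *Moduli of rank-2 vector bundles, theta divisors, and the geometry of curves in projective space*, J. Differential Geom. 35 (1992).

[Ca] A.-M. Castravet, *Rational families of vector bundles on curves I, II*, arXiv:math/0302133, math/0302135.

[CT] Cureton and Thorner, *A quasi-Riemann hypothesis for Dedekind zeta functions*, preprint hexagon:2610.00200v2 (2026).

[FMT] J. Franke, Yu. I. Manin, Yu. Tschinkel, *Rational points of bounded height on Fano varieties*, Invent. Math. 95 (1989).

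[Ga] R. Gao, *The geometric exceptional set for Fano threefolds*, arXiv:2610.23024.

[HN] G. Harder, M. S. Narasimhan, *On the cohomology groups of moduli spaces of vector bundles on curves*, Math. Ann. 212 (1975).

[Ka] M. Kapranov, *The elliptic curve in the S-duality theory and Eisenstein series for Kac–Moody groups*, arXiv:math/0001005.

[La] S. G. Langton, *Valuative criteria for families of vector bundles on algebraic varieties*, Ann. of Math. 101 (1975).

[Li] B. Liu, *Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis*, arXiv:2610.26835.

[LN] H. Lange, M. S. Narasimhan, *Maximal subbundles of rank two vector bundles on curves*, Math. Ann. 266 (1983).

[LRV] J. Li, S. L. Rydin Myerson, P. Vishe, *A two-dimensional delta symbol method and its application to pairs of quadratic forms*, arXiv:2411.11355.

[Lu] G. Lustig, *Über die Zetafunktion einer arithmetischen Mannigfaltigkeit*, Math. Nachr. 14 (1955).

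[Ne] P. E. Newstead, *Stable bundles of rank 2 and odd degree over a curve of genus 2*, Topology 7 (1968).

[OA] OpenAI, *The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$*, preprint, 30 September 2026.

[OP1] D. V. Osipov, A. N. Parshin, *Harmonic analysis on local fields and adelic spaces I, II*, Izv. Math. 72 (2008) and 75 (2011).

[OP2] D. V. Osipov, A. N. Parshin, *Harmonic analysis and the Riemann–Roch theorem*, arXiv:1107.0408.

[Pe1] E. Peyre, *Hauteurs et mesures de Tamagawa sur les variétés de Fano*, Duke Math. J. 79 (1995).

[Pe2] E. Peyre, *Points de hauteur bornée, topologie adélique et mesures de Tamagawa*, J. Théor. Nombres Bordeaux 15 (2003).

[Ra] S. Ramanan, *The moduli spaces of vector bundles over an algebraic curve*, Math. Ann. 200 (1973).

[Se] J.-P. Serre, *Topics in Galois theory*, 2nd ed., A K Peters, 2008.

[Th] M. Thaddeus, *Stable pairs, linear systems and the Verlinde formula*, Invent. Math. 117 (1994).

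[We] A. Weil, *Adeles and algebraic groups*, Birkhäuser, 1982.

[Yo] K. Yoshioka, *The Betti numbers of the moduli space of stable sheaves of rank 2 on $\mathbb P^2$*, J. Reine Angew. Math. 453 (1994).
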